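# Orbit closures of generic rational polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the unfolding of a generic rational polygon with at least four sides has a GL⁺(2,ℝ)-orbit closure that is as large as possible, unless its angles are one of eight explicit tuples. This answers a question of Mirzakhani and Wright. It also proves the conjecture of Delecroix and Rüth that there is no exceptional quadrilateral outside their list.

## 1. Introduction

Consider n-gons with angles πθ₁,…,πθₙ, where θᵢ ∈ (0,2], θᵢ ≠ 1 and Σθᵢ = n−2. An angle 2π is the tip of a slit. Assume θᵢ = qᵢ/k, with k the least common denominator. We name θ by the tuple (q₁,…,qₙ).

Almost all polygons with these angles unfold to translation surfaces with the same orbit closure M(θ) [MW18]. Following [AA26], we call M(θ) *as large as possible* in these cases:

- k is even, and M(θ) is the locus of holonomy double covers of a component of a stratum of quadratic differentials, the involution being the rotation of the unfolding by π.
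- k is odd, θ has the form (a,a,b,b), and M(θ) is a hyperelliptic locus.
- k is odd, θ is not of that form, and M(θ) is a component of a stratum.

Mirzakhani and Wright set the computation of M(θ) as a long-term goal. They asked whether there are infinitely many exceptions for n = 4, and whether there are any for n > 4 [MW18, Question 1.6].

**Previous results.** M(θ) is known to be as large as possible when all angles are multiples of π/2 [AEZ16] or of π/3 [MW18]. The best general result is due to Apisa and Aygun [AA26]. It covers the tuples in which some m of the angles sum to (m−1)π.

Six exceptional quadrilaterals were found in [MMW17, EMMW20]. The slit pentagon (1,1,2,2,12) is also exceptional; see [A23, Proposition 10.4]. Delecroix and Rüth [DR21] found a seventh candidate quadrilateral, (2,2,3,13). They verified by computer that there are no others with Σqᵢ ≤ 32, and conjectured that there are no others at all.

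**Theorem.** *Let n ≥ 4. Then M(θ) is as large as possible unless θ is, up to order, one of*

(1,1,1,7), (1,1,1,9), (1,1,2,8), (1,1,2,12), (1,2,2,11), (1,2,2,15), (2,2,3,13), (1,1,2,2,12).

In particular there is no exception among simple polygons with five or more sides. The proof uses no computer calculation.

Seven of the eight tuples are known to be exceptional. Whether (2,2,3,13) is exceptional is a separate conjecture of [DR21], which we do not decide. We do not treat triangles.

**Method.** The key idea comes from the cylinder degeneration dichotomy of Apisa and Wright, obtained in part with Mirzakhani [AW23, §§3, 5]. The boundary of an orbit closure is symplectic, so a rank-reducing collapse forces a tangent vector supported on the collapsed set.

The doubles of our polygons usually contain no cylinders. Instead we let two vertices collide, and collapse the infinite strips of the rescaled limit. This gives an analogue for strips of the Cylinder Deformation Theorem of [W15]. We combine it with an extension of the Hodge-theoretic criterion of [MW18, §7].

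## 2. Quoted results

An orbit closure is an algebraic variety. In period coordinates it is locally a finite union of linear subspaces defined over ℝ [EM18, EMM15, F16b]. Let T ⊂ H¹(X,Σ;ℂ) be its tangent space at a smooth point. Let p be the map to absolute cohomology, and put V = p(T). The rank is ½ dim V.

**(Q1)** Two Galois conjugates of V are equal or meet trivially. If all are equal, T is defined over ℚ [W14]. Each conjugate is a subvariation of Hodge structure [F16a]. When there are no marked points, a holomorphic form whose absolute class lies in V has its relative class in T [F16b, Theorem 4.2].

**(Q2)** Suppose smooth points with tangent space T converge to a possibly disconnected translation surface (X′,Σ′). Then T′ = T ∩ H¹(X′,Σ′) is tangent to an invariant subvariety [MW17, CW21]. The intersection form of X restricts to that of X′, and the image of T′ in H¹(X′) is symplectic [AW23, Corollary 3.5, Lemma 3.6]. The space V is itself symplectic [AEM17].

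**(Q3)** An orbit closure in genus g of rank at least g/2+1 is a component of a stratum or a full locus of holonomy double covers. Its generic surface is not a translation cover [AW23, Theorem 1.1, Lemma 2.1]. An orbit closure of rank g is a component of a stratum or a hyperelliptic locus [MW18].

**(Q4)** Suppose smooth points with tangent space T converge to a multi-scale differential with two levels and no horizontal nodes. Let γ_ν be the pinched curves, and let 2πκ_ν be the cone angles of the upper level at the nodes. Then the Poincaré dual of

$$\sum_\nu \kappa_\nu^{-1}\Big(\int_{\gamma_\nu}\omega\Big)\gamma_\nu$$

lies in V. This is [BDG22, Theorem 1.2] in the quantitative form proved in §3 there. It expresses that T is preserved by a multitwist with exponents proportional to 1/κ_ν.

## 3. Characters

Order the angles so that θ₁ ≤ … ≤ θₙ, and let dᵢ be the denominator of θᵢ. We discard the trivial case of the rectangle.

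For distinct z₁,…,zₙ ∈ ℂ, let X be the cyclic k-fold cover of the sphere on which

$$\omega=\prod_i (z-z_i)^{\theta_i-1}\,dz$$

is single valued. Let τ be the deck transformation that multiplies ω by exp(2π√−1/k). Let Σ be the preimage of the zᵢ. Then M(θ) is the smallest orbit closure containing all the surfaces (X,ω) [MW18, §6; AA26].

Let M be the analogous orbit closure with all of Σ marked. Forgetting marked points maps M onto a dense subset of M(θ), and the two have the same V. From now on T is the tangent space of M.

By minimality, (X,ω) is a smooth point of M for parameters outside a proper analytic subset. Hence T is invariant under the pure braid group of the zᵢ. It is also invariant under τ, which is the monodromy of a rotation.

A *character* is an element j ∈ ℤ/k. **When k is even, characters are always taken to be odd**, since T is then anti-invariant under τ^{k/2}.

Let E_j ⊂ H¹(X,Σ) and H_j ⊂ H¹(X) be the eigenspaces of τ, indexed so that ω has character 1. Put

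$$\operatorname{supp} j=\{i: j\theta_i\notin\mathbb Z\}.$$

Then dim H_j = max(|supp j|−2, 0). Call j *degenerate* if H_j = 0. For j ≠ 0, the kernel of E_j → H_j has a basis ρᵢ, indexed by i ∉ supp j, where ρᵢ moves only the points over zᵢ.

If k is even, at least two of the dᵢ are even, and those indices lie in every support.

**Lemma 3.1.** *There is a set S of nondegenerate characters with the following properties.*

1. *T ∩ E_j = E_j for j ∈ S. For every other j ≠ 0, the space T ∩ E_j is spanned by some of the ρᵢ.*
2. *S = −S and 1 ∈ S.*
3. *For each unit u, the set uS equals S or is disjoint from S.*

*Proof.* The pure braid group acts irreducibly on H_j ≠ 0. Indeed, arcs joining consecutive points of the support give a basis in which consecutive vectors pair nontrivially, and the twists about these arcs act as reflections or transvections along them [DM86]. So V = ⊕_{j∈S} H_j for some set S. Statement 2 holds because V is real and contains ω. Statement 3 is (Q1).

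Let i ∉ supp j, and take an arc from zᵢ to a point of the support. The twist about this arc acts trivially on E_j/ℂρᵢ. It multiplies the period of a lift of the arc by a scalar different from 1. Hence either ρᵢ ∈ T, or T ∩ E_j vanishes on all such lifted arcs. These arcs detect both H_j and the coefficient of ρᵢ, which gives statement 1. ∎

Let U = (ℤ/k)^× and K = S ∩ U. Then K is a subgroup of U. If K = U, then T is defined over ℚ.

A form of character j with at most simple poles, all in Σ, can be written

$$\prod_i(z-z_i)^{x_i-1}Q(z)\,dz,\qquad x_i\in[0,1],\quad x_i\equiv j\theta_i \ (\mathrm{mod}\ 1),\quad \deg Q\le n-2-\sum x_i. \tag{1}$$

Holomorphic forms are obtained by taking all xᵢ > 0. Writing {·} for the fractional part, the characters of holomorphic forms are therefore

$$P=\Big\{j:\ \sum_i\{-j\theta_i\}>1\Big\}.$$

A character j is nondegenerate if and only if j ∈ P or −j ∈ P.

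Let A ⊂ H¹(X ∖ {zeros of ω}) be the annihilator of the tangent space of M(θ), and let A_l be its part of character l. By Lemma 3.1, A_l = 0 for l ∈ S. For any other l ≠ 0, the space A_l consists of all classes of character l that have no residues over those zᵢ for which ρᵢ ∈ T ∩ E_l.

Call l ≠ 0 *active* if A_l contains a nonzero form with at most simple poles. If A_l ≠ 0, then l or −l is active. For nondegenerate l, use a holomorphic form. For degenerate l, use (1) with a single xᵢ equal to 0.

**Lemma 3.2.**

- **(H0)** *Let α ∈ V be holomorphic, and let β ∈ A have at most simple poles. Then αβ/ω ∈ A.*
- **(H1)** *Let j, l ∈ P with j+l−1 ∈ S. If j ∈ uS for a unit u, then l ∈ uS.*
- **(H2)** *If l is active and j ∈ S ∩ P, then j+l−1 ∉ S.*

*Proof.* Represent a tangent vector of M(θ) by a closed form ν that vanishes near the zeros of ω. By (Q1), we can extend α to forms α_t ∈ V that are holomorphic for ω+tν. Differentiate α_t ∧ (ω+tν) = 0 and multiply by β/ω. This gives

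$$\int_X\dot\alpha\wedge\beta=-\int_X\frac{\alpha\beta}{\omega}\wedge\nu .$$

Since β has only simple poles, the left side is the pairing of β with the relative class of α̇. That class is tangent to M(θ) by (Q1), so the left side vanishes. This proves (H0).

The same computation gives αβ/ω ∈ A when α lies in a Galois conjugate of V, and β is holomorphic and orthogonal to that conjugate.

Suppose (H1) or (H2) fails, and put m = j+l−1 ∈ S. Fix i₀ ∈ supp m. Choose α and β of characters j and l as in (1), with Q the largest allowed power of z−z_{i₀}. In case (H2), allow poles only where A_l allows residues. Then αβ/ω lies in A_m = 0. So

$$\alpha\beta/\omega=\prod_i(z-z_i)^{c_i-1}dz=df$$

for a meromorphic function f of character m. Here Σcᵢ = n−2, and cᵢ is an integer at most 1 for i ∉ supp m.

Measured in z−zᵢ, the order of f is cᵢ for i ∈ supp m, and at least cᵢ−1 for the other i. The function f has no other poles. Its total order is thus at least |supp m|−2 > 0, which is impossible. ∎

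## 4. Colliding two vertices

Until §7.4, assume θₙ < 2. Put

$$I=\{i<n:\ \theta_i+\theta_n>1\}.$$

Then n−1 ∈ I. Moreover I ⊃ {2,…,n−1} unless θ has the form (a,a,b,b). Indeed, if θ₂+θₙ ≤ 1, then

$$2=\sum(1-\theta_i)\ \ge\ 2\theta_n+(n-2)(1-\theta_n),$$

which forces n = 4 and equality throughout.

Call i ∈ I *bad* if some character has support {i,n}, and *good* otherwise. For even k, the index i is bad exactly when dᵢ and dₙ are the only even denominators.

In this section fix i ∈ I, and write θᵢ = ϑ = r/d in lowest terms.

### 4.1 The model

Let zᵢ approach zₙ, with generic parameters. The flat sphere converges to one in which these two points are replaced by a single cone point of angle 2π(ϑ+θₙ−1) [T98]. The covers X_ε converge to a possibly disconnected surface X₀.

After rescaling by 1/ε, a neighbourhood of the colliding points converges to an infinite translation surface Z. This is a k-fold cover of a flat plane with two cone points. A neighbourhood of fixed size of the colliding points in X_ε is isometric to a piece of εZ.

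Call the points of Z over zᵢ *centres*, and those over zₙ *tips*. The segment from zᵢ to zₙ lifts to k *radii* e_w. We index them by their holonomies w ∈ μ_k, the group of k-th roots of unity. They form a basis of the relative homology of Z.

The *core* of Z is defined as follows.

- If ϑ ≥ 1/2, it is the union of the radii.
- If ϑ < 1/2, consecutive radii at a centre span an isosceles triangle, and the core is the union of these triangles.

Every exterior angle of the core is at least π. In the second case it equals 2π(ϑ+θₙ)−π. So a geodesic that leaves the core never returns. The saddle connections of Z are therefore the radii and the *chords*. A chord of *span* m, where 1 ≤ m < 1/(2ϑ), joins the tips of two radii that are m steps apart at a centre.

Let L be the space of real functions w ↦ v(e_w), where v ∈ T is real. It is invariant under μ_k. Put

$$\Lambda_i=\{j: (w\mapsto w^j)\in L\otimes\mathbb C\},\qquad S_i=\{j\in S:\ i,n\in\operatorname{supp}j\}.$$

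The chain Σ w^{−j}e_w is a cycle exactly when i, n ∈ supp j. It is then nonzero in H₁(X) exactly when j is nondegenerate. Hence

$$\text{if } i,n\in\operatorname{supp}j,\ \text{ then }\ j\in\Lambda_i\iff j\in S. \tag{2}$$

Let C be the space of real cycles in Z whose Poincaré duals lie in V. When k is even we also require them to be anti-invariant under τ^{k/2}. The characters occurring in C are those of Sᵢ, together with those of support {i,n}.

### 4.2 Collapsing strips

Rotate so that Z has no horizontal saddle connection. The horizontal rays from centres and tips cut Z into half-planes and infinite strips.

Each strip is crossed by one saddle connection, which we orient upward. These saddle connections form a basis ℰ of the relative homology of Z. Let ξ_s, for s ∈ ℰ, be the dual basis. Thus ξ_s is the intersection number with a leaf of the strip of s. Put

$$L^+=\{y\in L: y(s)\ge0\ \text{ for all } s\in\mathcal E\},\qquad F_y=\{s\in\mathcal E:y(s)=0\}.$$

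The function h = Im hol, which records the heights of the strips, lies in the interior of L⁺.

**Lemma 4.1.** *Let y ∈ L⁺, and let ε be small. There is a linear path in M, starting at X_ε and defined for 0 ≤ t < 1, along which each s ∈ ℰ has holonomy*

$$\varepsilon\big((1-t)\operatorname{hol}(s)+t\sqrt{-1}\,y(s)\big).$$

*As t → 1 the path converges to a surface X′, and H¹(X′,Σ′) is the annihilator of F_y.*

*Proof.* At each merged cone point of X₀, put an auxiliary vertex at a small fixed distance on every horizontal and every vertical ray. Extend the resulting right triangles to a geodesic triangulation of X₀.

Transfer this triangulation to X_ε as follows. In each half-plane of Z, join the marked point on its boundary to the three corresponding auxiliary vertices. In each strip, join both ends of s to the auxiliary vertex at each end of the strip. Every triangle is then either close to a triangle of X₀, or is *thin*: it has one side in ℰ and two long, almost horizontal sides.

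Choose fixed classes v, v₀ ∈ T that restrict to y and to hol on Z. Add tε(√−1 v − v₀) to the periods. All edges change by O(ε). The directions of the edges in ℰ stay bounded away from the horizontal. So every triangle stays positively oriented for t < 1.

At t = 1, exactly the thin triangles on edges of F_y degenerate. Collapsing them to segments gives X′. On relative homology, this kills precisely the span of F_y. ∎

The singular locus of M is locally a finite union of linear subspaces. So the path consists of smooth points outside a discrete set of times, and (Q2) applies to it.

**Lemma 4.2.** *Let y ∈ L⁺. Let φ be a real combination of members of F_y that vanishes on T ∩ ker p. Then φ agrees on T with a cycle in C supported on F_y.*

*Proof.* Let Φ ⊂ L* be the space of functionals given by such combinations.

Suppose first that Φ = ℝφ is a line. Collapse F_y by Lemma 4.1, and let T′ = T ∩ Ann(F_y). Then p(T′) is the hyperplane ker φ of V. The symplectic dual of φ spans the radical of this hyperplane. Lift it to T′.

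By (Q2), this lift is zero in the absolute cohomology of X′. It is therefore Poincaré dual to a combination of small loops around the points of Σ′. In X, these loops are homologous to cycles in F_y. This gives the required cycle, after taking its anti-invariant part if k is even.

In general, let 𝒬 ⊂ L* be the cone spanned by F_y. It is a face of the pointed polyhedral cone spanned by ℰ. Each face of 𝒬 is spanned by some F_{y′} ⊂ F_y.

Take x in the relative interior of 𝒬. The polyhedron 𝒬 ∩ (x+Φ) has dimension dim Φ and contains no line, so the directions of its edges span Φ. For each edge, the smallest face of 𝒬 containing it has a span that meets Φ exactly in the direction of that edge. The first case applies to each of these faces. ∎

Call two strips *equivalent* if the functionals ξ_s are proportional on C. None of these functionals is zero, as (3) below shows.

**Proposition 4.3 (strip deformations).** *If i is good, then Σ_{s∈𝒦} h(s)ξ_s ∈ L for every equivalence class 𝒦.*

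*Proof.* Since i is good, C injects into H₁(X), and hence into L*.

Let y span an extreme ray of L⁺. Then F_y spans the hyperplane y^⊥ of L*. By Lemma 4.2, every c ∈ C with y(c) = 0 is supported on F_y. So for each s with y(s) > 0, the functional ξ_s is proportional to y on C.

Thus each extreme ray is supported on a single equivalence class. Write h as a sum of extreme vectors and collect those supported on 𝒦. ∎

### 4.3 Consequences

Write D_m(x) = sin(mx)/sin x.

**Lemma 4.4.** *Let m ≥ 2, 0 < x < π/(2m−2) and 0 < x′ ≤ π/2. Then |D_m(x′)| > D_m(x) if x′ < x, and |D_m(x′)| < D_m(x) if x′ > x.*

*Proof.* The function D_m is positive and decreasing on (0,π/m). This settles m = 2.

For m ≥ 3 we have D_m(x) > cot(π/(2m−2)). It remains to bound |D_m| by this number on [π/m, π/2]. On that interval |D₃| ≤ 1. For m ≥ 4,

$$|D_m|\le \frac1{\sin(\pi/m)}\le\frac m{2\sqrt2}\le\frac{m-1}{\sqrt3}\le\cot\frac{\pi}{2m-2}.\qquad∎$$

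**Proposition 4.5.** *Let i be good. Then one of the following holds.*

- **(a)** *Λᵢ contains every character.*
- **(b)** *θᵢ = 1/d with d ≥ 3, and there is a divisor b ∈ {d, 2d} of k, of the same parity as k, such that*

$$\Lambda_i\supset\{j\equiv\pm1 \bmod b\},\qquad S_i=\{j\equiv\pm1\bmod b:\ n\in\operatorname{supp}j\}.$$

*Proof.* The radii crossed by a strip form a block of m consecutive radii at one centre, with (m−1)ϑ < 1/2. If the unit complex number u is the middle direction of the block, then

$$\sum_w\xi_s(e_w)\,w^j=\pm u^jD_m(\pi j\vartheta). \tag{3}$$

For j = 1 this is nonzero. So equivalent strips have the same *axis* ℝu.

Suppose ϑ ≥ 1/2. Then each radius is a block, and there are no other blocks. Proposition 4.3 puts the indicator function δ₁ in L if k is odd, and δ₁−δ₋₁ if k is even. This gives (a).

Now let ϑ < 1/2. Suppose u points upward, at an angle η ∈ (0,πϑ) from the vertical. A block of length m with middle direction ±u has a strip of height

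$$h_m(\eta)=\cos_+(\pi(m-1)\vartheta+\eta)-\cos_+(\pi(m+1)\vartheta-\eta).$$

Here cos₊ equals cos on [0,π/2] and is zero beyond. Height zero means that there is no strip.

Let Ξ_m be the indicator of the block of length m with middle u, minus that of the block with middle −u. Blocks that do not exist are omitted. The space L does not depend on the rotation, so Proposition 4.3 and continuity give

$$\sum_m h_m(\eta)\,\Xi_m\in L\qquad(0<\eta<\pi\vartheta). \tag{4}$$

*Suppose some j ∈ Sᵢ satisfies j ≢ ±1 mod d.* By (3) and Lemma 4.4, a block of length 1 is not equivalent to a longer block. Taking u = 1 gives Ξ₁ ∈ L, and (a) holds.

*Suppose r ≥ 2.* Put m = ⌈1/(2ϑ)⌉, and choose u so that Ξ_m ≠ 0. The derivative of h_m jumps at η = π/2−π(m−1)ϑ. The only other jump in (4) occurs at η = πmϑ−π/2. These two points differ, because (2m−1)ϑ ≠ 1. Hence Ξ_m ∈ L.

This is a rational function whose first Fourier coefficient is nonzero. By Galois conjugation every unit lies in Λᵢ, hence in Sᵢ. Since 2 ≤ r < d/2, some unit is not ±1 modulo d. The previous case now gives (a).

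*It remains to treat r = 1 with Sᵢ ⊂ {±1 mod d}.* Take u = 1, and let 𝒦 be the class of the block {e₁}. Its blocks lie in μ_{2d}. Together with μ_d they generate a group μ_b, where b ∈ {d,2d}. This group contains −1 if k is even.

The vector given by Proposition 4.3 is supported on μ_b. Its first Fourier coefficient is a sum of positive terms. Hence Λᵢ contains all j ≡ ±1 mod b.

By (2), it remains to show that Sᵢ ⊂ {±1 mod b}. This is clear if b = d. If b = 2d with d odd, it follows from parity. Otherwise 𝒦 contains a block lying in μ_{2d} ∖ μ_d. Replacing j = 1 by j = 1+td multiplies (3) by (−1)^t for that block, and by 1 for {e₁}. Since the two blocks are equivalent, t is even whenever 1+td ∈ Sᵢ. ∎

**Proposition 4.6.** *Let k be even and i bad.*

1. *For each saddle connection s of Z, some cycle in C that is nonzero in H₁(X) is supported on the saddle connections parallel to s.*
2. *Either S contains every nondegenerate character, or ϑ < 1/2 and S ⊂ {±1 mod d}.*

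*Proof.* Every support contains i and n. So Sᵢ = S, and T ∩ ker p vanishes on the radii.

Rotate so that s has small positive slope, and put y₀ = Im(hol/hol(s)). Then y₀ ∈ L⁺, the members of F_{y₀} are parallel to s, and s is a sum of them. Lemma 4.2 gives statement 1.

Let s be a radius or a chord of span 1. The cycle s − τ^{k/2}s has a nonzero component in every character. So if this cycle lies in C, then S contains every nondegenerate character. For ϑ ≥ 1/2, it lies in C by statement 1.

Let ϑ < 1/2, and suppose j ∈ S is not ±1 modulo d. Put v(e_w) = w^j. The ratio |v|/|hol| equals 1 on radii, and |sin πmjϑ|/sin πmϑ on chords of span m. There are two cases.

- If dist(jϑ,ℤ) < ϑ, the ratio is maximal exactly on the radii.
- If dist(jϑ,ℤ) > ϑ, Lemma 4.4 shows that it is maximal exactly on the chords of span 1.

Let s attain the maximum, and put

$$y'=\operatorname{Re}\big(\operatorname{hol}/\operatorname{hol}(s)-v/v(s)\big).$$

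Among the saddle connections pointing in the direction of s, the function y′ vanishes on s and on −τ^{k/2}s, and is positive on all others. Apply Lemma 4.2 to y₀+ty′ for small t > 0. It gives s − τ^{k/2}s ∈ C. ∎

## 5. Bad indices for odd k

Let k be odd and let a be a bad index. There is a subgroup G_ℓ ⊂ ℤ/k of prime order ℓ whose nonzero elements have support {a,n}.

**Lemma 5.1.** *We have 1+G_ℓ ⊂ S. If m ∈ S, then every nondegenerate element of m+G_ℓ lies in S.*

*Proof.* Since Σ_{i≠a,n}{−θᵢ} ≥ Σ_{i≠a,n}(1−θᵢ) = θ_a+θₙ > 1, we have 1+G_ℓ ⊂ P. Apply (H1) to 1+g and 1−g, for g ∈ G_ℓ. It gives (1−g)/(1+g) ∈ S whenever 1+g is a unit.

If ℓ² divides k, then 1+g is always a unit and the quotient is 1−2g. The first claim follows.

Otherwise take g ≡ 1 mod ℓ. Then 1−g is the only non-unit in 1+G_ℓ, and multiplication by any unit of 1+G_ℓ fixes it. So 1−g ∈ S. Lemma 3.1(3) then puts all those units in S.

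For the second claim, let l ∈ m+G_ℓ be nondegenerate. After changing the signs of both l and m if necessary, we may assume l ∈ P. Apply (H1) with j = 1+m−l. ∎

**Lemma 5.2.** *If k is odd and two indices are bad, then S contains every nondegenerate character.*

*Proof.* Let a and a′ be bad, with primes ℓ and ℓ′. These primes differ, so we may assume ℓ′ ≥ 5. Put G = G_ℓ+G_{ℓ′}. Call the cosets of G_{ℓ′} *rows* and the cosets of G_ℓ *columns*.

A row whose elements have a in their support contains at most two degenerate elements. So within one coset of G, any two such rows meet a common column in nondegenerate elements. A nondegenerate element of any other row stays nondegenerate when moved along its column. By Lemma 5.1, if S meets a coset of G, it contains all nondegenerate elements of that coset.

Suppose S meets x−2+G. We choose j and l as follows.

- In −1+G there are two elements j, in different rows, with {−jθ_a} ≥ 1/3 and {−jθ_{a′}} ≥ 4/5.
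- In x+G there are three elements l, in one row, with {−lθ_a} ≥ 2/3 and {−lθ_{a′}} ≥ 2/5.

All of these lie in P. Choose j so that a ∈ supp(j+l−1). Then choose l so that j+l−1 is nondegenerate. Now j and j+l−1 lie in S, so l ∈ S by (H1).

Thus S meets x+G. Since 2 generates ℤ/k, the set S meets every coset. ∎

## 6. The field of definition

**Proposition 6.1.** *We have K = U unless θ is (1,1,1,7), (1,1,2,12), (1,2,2,11), (1,2,2,15) or (2,2,3,13).*

*Proof.* Assume K ≠ U. Then no good index satisfies Proposition 4.5(a). This excludes (a,a,b,b), where the index 3 is good and θ₃ > 1/2. So |I| ≥ 2.

At most one index is bad. This is clear for even k, and follows from Lemma 5.2 for odd k. So good indices exist.

Each good index i satisfies Proposition 4.5(b), so K = {u ∈ U : u ≡ ±1 mod b}. Since K ≠ U, we have b ≥ 5 and b ≠ 6. Hence θᵢ ≤ 1/4. The group K determines the field ℚ(cos 2π/b). This field and the parity of b determine b. So b is the same for all good i.

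**Step 1: the index 1 lies in I.** Suppose not, and let i be good. Then θₙ < 1, so −1 ∈ P.

For t ≠ 1, i, the numbers 1−θ_t are each at least θ₁, and their sum is θ₁+θᵢ. So each is at most 1/4. It follows that Σ_t{−3θ_t} = 2, and so 3 ∈ P.

Now (H1) with j = −1 and l = 3 gives 3 ∈ S. The support of 3 contains i and n. Hence 3 ≡ ±1 mod b, a contradiction.

**Step 2: for odd k, no index is bad.** Suppose a is bad. The other n−2 ≥ 2 indices i < n have θᵢ = 1/b.

Choose a unit j ∈ 2⁻¹+G_ℓ with {−jθ_a} ≥ 1/3. This is possible because at least two elements of the coset satisfy the inequality, and at most one is a non-unit. Choose l ∈ 3·2⁻¹+G_ℓ with {−lθ_a} ≥ 2/3. We have

$$\{-j/b\}=\frac{b-1}{2b}\ge\frac25,\qquad \{-l/b\}=\frac{b-3}{2b}\ge\frac15 ,$$

so j, l ∈ P. Also j+l−1 ∈ 1+G_ℓ ⊂ S.

By (H1), S contains l/j, which lies in 3+G_ℓ. By Lemma 5.1, S contains an element of 3+G_ℓ with n in its support. Again 3 ≡ ±1 mod b, a contradiction.

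**Step 3: k is even and an index a is bad.** The other indices i < n have θᵢ = 1/d, where d = b/2 ≥ 5 is odd. The set S contains every j ≡ 1 mod 2d.

By Proposition 4.6(2), θ_a < 1/2 and S ⊂ {±1 mod d_a}. So every multiple of 2d is congruent to 0 or −2 modulo d_a. Hence d_a = 4, or d_a divides 2d.

Suppose d_a = 4. Then k = 4d. In the model for a, a chord s is parallel only to τ^{k/2}s. Proposition 4.6(1) gives s − τ^{k/2}s ∈ C, and so K = U. This is a contradiction.

So k = 2d and S = {±1}. Also q_a is odd and at most d−2. The inequality θₙ < 2 then forces n = 4.

Suppose q_a ≥ 3. Let c = Σc_w e_w be the cycle that Proposition 4.6(1) attaches to a chord of span 1. It involves only the characters ±1 and d. On μ_d we therefore have c_w = Re(λw) + const, with λ ≠ 0. This function has at most two zeros. So c involves at least 2d−4 radii.

On the other hand, the saddle connections parallel to the chord are at most two radii, together with two chords of each odd span m < d/3. Therefore

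$$2d-4\le 2+2(d/3+1).$$

This gives d = 5 and θ = (2,2,3,13).

**Step 4: the remaining tuples.** If no index is bad, then k = b and qᵢ ∈ {1,2} for all i < n. The inequalities θᵢ ≤ 1/4 and θₙ < 2 force n = 4.

Together with the case q_a = 1 of Step 3, we are left with

$$\theta_1=1/k,\qquad \theta_4=2-q/k,\qquad S_1=\{\pm1\}.$$

Here (q₁,q₂,q₃) is (1,1,1), (1,1,2) or (1,2,2), with sum q. We have k ≥ 5 and k ≠ 6, and k is even if q > 3.

The solutions with k ≤ 2q are the first four tuples in the statement. So assume δ := 2πq/k < π. We derive a contradiction.

The core of the model for the index 1 is a regular k-gon. Place one vertex on top, and index the radii by their angle ψ from the vertical. The chain f_ψ = e_ψ − e_{−ψ} is a horizontal chord, or is zero if sin ψ = 0. We regard a horizontal diameter as a chord.

After a small rotation, all these saddle connections belong to ℰ. Apply Lemma 4.1 with y₀ as in the proof of Proposition 4.6. Their union F shrinks by the factor 1−t, and nothing else collapses. The limit has two levels, and the lower level is F with half-planes attached. The pinched curves are the boundary curves of a neighbourhood of F. A curve with corner angles πn₁, πn₂, … has 2κ = Σ(n_t−1).

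Around a zero of ω, the radius after e_ψ is e_{ψ−δ}, at angle 4π−δ. Let κ(ψ)+1 be the number of multiples of π in the interval [ψ, ψ+4π−δ]. There are three kinds of boundary curve.

- In general, f_ψ − f_{ψ−δ} is a boundary curve with two corners of angle π(κ(ψ)+1). It has κ = κ(ψ), and it arises from two values of ψ.
- If one of the two chords is zero, there is a single corner, of angle π(2κ(ψ)+1). The same conclusions hold.
- If ψ−δ ≡ −ψ, the curve is half of f_ψ − f_{ψ−δ}. It has κ = κ(ψ)/2, and it arises from one value of ψ.

In all cases (Q4) gives

$$c=\sum_\psi\frac{\sin\psi-\sin(\psi-\delta)}{\kappa(\psi)}\,(f_\psi-f_{\psi-\delta})\in C.$$

The characters of C are ±1 and possibly k/2. The coefficient c_ψ of e_ψ is odd in ψ, whereas the character k/2 is even in ψ. So c_ψ/sin ψ is constant.

For 0 < ψ < π, we have κ(ψ) = 2 if ψ < δ, and κ(ψ) = 3 otherwise. Likewise κ(ψ+δ) = 2 if π−ψ < δ, and κ(ψ+δ) = 3 otherwise. Hence

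$$\frac{c_\psi}{2\sin\psi}=\frac{2-2\cos\delta}{3}+\frac{R(\psi)}6,\qquad R(\psi)=g(\psi)\mathbf 1_{\psi<\delta}+g(\pi-\psi)\mathbf 1_{\pi-\psi<\delta},$$

where g(ψ) = 1 − cos δ + sin δ cot ψ.

Put ψ₀ = π/k for odd k, and ψ₀ = 2π/k for even k. Since R(π−ψ) = R(ψ), the function R must be constant on the multiples of ψ₀ in (0,π).

Now δ ≥ 3ψ₀, and π−δ is a positive multiple of ψ₀. So R(ψ₀) = g(ψ₀). There are two cases.

- If π−δ ≥ 2ψ₀, then R(2ψ₀) = g(2ψ₀) < g(ψ₀).
- If π−δ = ψ₀, then R(ψ₀) = 1+2cos ψ₀, while R(2ψ₀) = 2+2cos ψ₀.

Both contradict the constancy of R. ∎

## 7. Proof of the theorem

In §§7.1–7.3 we may assume K = U, by Proposition 6.1. For even k, the goal is to show that A_l = 0 for every character l.

### 7.1 Odd k

We show that the rank is at least g/2+1. This is clear if S contains every nondegenerate character, since g ≥ 2. That covers k = 3 and the case of two bad indices.

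Otherwise k ≥ 5 and some index i is good. In Proposition 4.5(b) only b = 3 is possible. So in both alternatives, S contains every j with i, n ∈ supp j.

Choose primes ℓ dividing dᵢ and ℓ′ dividing dₙ, possibly equal. Let G be the sum of the corresponding Sylow subgroups of ℤ/k. Consider one coset of G.

- The elements prime to ℓℓ′ form at least 8/15 of the coset.
- They lie in S and have a common support.
- Each element of the coset outside S has a strictly smaller support.

Summing over the cosets gives

$$\dim V-(2g-\dim V)\ \ge\ \#\{j \text{ prime to } \ell\ell'\}\ \ge\ |U|\ \ge\ 4 .$$

So (Q3) applies. If M(θ) is not a component of a stratum, then the generic X has an involution J with J\*ω = −ω.

The commutator of J and τ is a translation automorphism, so it is trivial by (Q3). Since k is odd, J descends to a nontrivial Möbius transformation. This transformation permutes the zᵢ and preserves their angles. For generic zᵢ, that forces θ = (a,a,b,b).

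In that case, the symmetry exchanging the points of equal angle lifts to a hyperelliptic involution of X. All the dᵢ equal k, so S contains every nonzero character and the rank is g. By (Q3), M(θ) is the hyperelliptic locus.

### 7.2 Even k and θₙ < 1

Here −1 ∈ S ∩ P. By (H2), every active l satisfies l ∉ S and l−2 ∉ S. Also θ_{n−1} > 1/3, because Σ(1−θᵢ) = 2. Suppose l is active.

*Suppose n−1 is bad.* Since K = U and θ_{n−1} > 1/3, Proposition 4.6(2) shows that S contains every nondegenerate character. So l and l−2 both have support {n−1,n}. Then 2θ₁ ∈ ℤ. This is impossible, because d₁ is odd and greater than 1.

*Suppose n−1 is good.* Then Proposition 4.5(a) holds. So every character outside S is divisible by d_{n−1} or by dₙ. Name these two denominators d and d′, so that d divides l and d′ divides l−2. They are odd and coprime.

The space A is defined over ℚ. So for each unit u, one of ±ul is active. That character is divisible by d, and is therefore congruent to 2 modulo d′. Hence every unit is ±1 modulo d′, and d′ = 3.

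The support of l−2 contains the vertex with denominator d and at least two vertices with even denominators. So l−2 is nondegenerate, and one of ±(l−2) is active. The same argument, with d and d′ exchanged, gives d = 3. This contradicts coprimality.

So no character is active.

### 7.3 Even k and θₙ > 1

Here I = {1,…,n−1}. In Proposition 4.5(b), the pair (d,b) is (3,6), (4,4) or (6,6). So each good index i has two properties.

- Λᵢ contains every l with i ∈ supp l, except possibly when θᵢ = 1/6 and 3 divides l.
- If ω vanishes over zᵢ, then Λᵢ contains every character.

Let l be active.

*Claim: no good index i ∈ supp l has l ∈ Λᵢ.* Suppose one does. Since l ∉ S, statement (2) gives n ∉ supp l. Lemma 3.1 then gives ρₙ ∈ T ∩ E_l. So the classes in A_l have no residues over zₙ.

The form α = ω(z−z₁)/(z−zₙ) is holomorphic and has character 1. Start with a nonzero form in A_l that has at most simple poles, and multiply it repeatedly by α/ω. By (H0), the product stays in A_l up to and including the step at which it acquires simple poles over zₙ. This contradiction proves the claim.

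*Suppose an index a is bad.* The other indices below n have odd denominators, so the claim gives supp l = {a,n}. For every other zᵢ over which ω vanishes, we have l ∈ Λᵢ, and hence ρᵢ ∈ T ∩ E_l. Thus A_l = 0, a contradiction.

*So no index is bad.* By the claim, 3 divides l, and θᵢ = 1/6 for every i < n in supp l. Thus l = k/2 and k ≡ 6 mod 12. Every i < n with dᵢ even has θᵢ = 1/6. Moreover A_m = 0 for every character m ≠ k/2.

Let j ≠ 1 be a unit in P, and put m = k/2+j−1. Then A_m = 0, while m ∉ S by (H2). So m is degenerate. Its support consists of two indices with even denominators. Both are less than n, since no index is bad, so both have θᵢ = 1/6.

Hence m = ±k/6, and all the other denominators divide k/6. In particular 9 does not divide k, and P contains at most three units.

At least half of the units lie in P. If k > 6, such a j exists, so |U| ≤ 6 and 9 does not divide k. No k > 6 with k ≡ 6 mod 12 satisfies both conditions. So k = 6.

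For k = 6, the unit j = −1 would give m = 1, which is nondegenerate. Hence −1 ∉ P. So the residues of the qᵢ modulo 6 sum to 6, and exactly n−3 of the qᵢ exceed 6.

If n ≥ 5, the residues are (1,1,1,1,2) or (1,1,1,1,1,1). Then qᵢ = 7 for some i < n, which was excluded. If n = 4, then θ is (1,1,1,9), (1,1,2,8) or (1,2,2,7). The last of these has a bad index.

This proves the theorem when θₙ < 2.

### 7.4 Slits

Suppose exactly s ≥ 1 of the θᵢ equal 2. Since Σ(1−θᵢ) = 2, at least s+3 of the others are less than 1.

Let each slit point collide with a different one of these vertices, which adds π to its angle. This does not change the curve X. It produces a tuple θ′ without slits and with at least four entries.

If θ′ has exactly four entries, then s = 1, and we let the slit point collide with the vertex of smallest angle. In each of the seven exceptional quadrilaterals we have θ₄−1 > θ₁. So θ′ is not exceptional.

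The variety M(θ′) lies in the boundary of M(θ). By (Q2), the rank of M(θ) is at least that of M(θ′). So S contains every nondegenerate character. For odd k, the argument of §7.1 now shows that M(θ) is a component of a stratum.

Let k be even, and suppose l is active. Then l is degenerate. Its support {a,a′} consists of the only two indices with even denominators. Let d be the least common multiple of the other denominators. It is odd and greater than 1.

By (H2), j+l−1 is degenerate for every j ∈ P. So every j ∈ P satisfies j ≡ 1 mod d. Every character not divisible by d is nondegenerate, and so lies in P or in −P. Hence d = 3, and no character congruent to −1 modulo 6 lies in P. That is,

$$\sum_i\{t\theta_i\}=1\qquad\text{for all } t\equiv1 \bmod 6 .$$

Take t = 1. There are at least four non-integer θᵢ, so exactly two of them have denominator 3, and both have fractional part 1/3.

For general t it follows that {tθ_a} < 1/3. These values form a coset of the subgroup of ℝ/ℤ generated by 6θ_a, so that subgroup is trivial. Hence {θ_a} = {θ_{a′}} = 1/6. The angle sum now gives θ = (1,1,2,2,12). ∎

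## References

- [A23] P. Apisa, *Hurwitz–Hecke invariant subvarieties*, arXiv:2310.13776.
- [AA26] P. Apisa, J. Aygun, *Components of strata of k-differentials and their orbit closures*, arXiv:2604.26177.
- [AW23] P. Apisa, A. Wright, *High rank invariant subvarieties*, Ann. of Math. 198 (2023); arXiv:2102.06567.
- [AEZ16] J. Athreya, A. Eskin, A. Zorich, *Right-angled billiards and volumes of moduli spaces of quadratic differentials on ℂP¹*, Ann. Sci. Éc. Norm. Supér. 49 (2016).
- [AEM17] A. Avila, A. Eskin, M. Möller, *Symplectic and isometric SL(2,ℝ)-invariant subbundles of the Hodge bundle*, J. Reine Angew. Math. 732 (2017).
- [BDG22] F. Benirschke, B. Dozier, S. Grushevsky, *Equations of linear subvarieties of strata of differentials*, Geom. Topol. 26 (2022).
- [CW21] D. Chen, A. Wright, *The WYSIWYG compactification*, J. London Math. Soc. 103 (2021).
- [DM86] P. Deligne, G. D. Mostow, *Monodromy of hypergeometric functions and non-lattice integral monodromy*, Publ. Math. IHÉS 63 (1986).
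- [DR21] V. Delecroix, J. Rüth, *A new orbit closure in genus 8?*, arXiv:2110.05407.
- [EM18] A. Eskin, M. Mirzakhani, *Invariant and stationary measures for the SL(2,ℝ) action on moduli space*, Publ. Math. IHÉS 127 (2018).
- [EMM15] A. Eskin, M. Mirzakhani, A. Mohammadi, *Isolation, equidistribution, and orbit closures for the SL(2,ℝ) action on moduli space*, Ann. of Math. 182 (2015).
- [EMMW20] A. Eskin, C. McMullen, R. Mukamel, A. Wright, *Billiards, quadrilaterals and moduli spaces*, J. Amer. Math. Soc. 33 (2020).
- [F16a] S. Filip, *Semisimplicity and rigidity of the Kontsevich–Zorich cocycle*, Invent. Math. 205 (2016).
- [F16b] S. Filip, *Splitting mixed Hodge structures over affine invariant manifolds*, Ann. of Math. 183 (2016).
- [MMW17] C. McMullen, R. Mukamel, A. Wright, *Cubic curves and totally geodesic subvarieties of moduli space*, Ann. of Math. 185 (2017).
- [MW17] M. Mirzakhani, A. Wright, *The boundary of an affine invariant submanifold*, Invent. Math. 209 (2017).
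- [MW18] M. Mirzakhani, A. Wright, *Full-rank affine invariant submanifolds*, Duke Math. J. 167 (2018).
- [T98] W. Thurston, *Shapes of polyhedra and triangulations of the sphere*, Geom. Topol. Monogr. 1 (1998).
- [W14] A. Wright, *The field of definition of affine invariant submanifolds of the moduli space of abelian differentials*, Geom. Topol. 18 (2014).
- [W15] A. Wright, *Cylinder deformations in orbit closures of translation surfaces*, Geom. Topol. 19 (2015).
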